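\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\gain}{\operatorname{gain}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\proof}{\noindent{\bf Proof.} }
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Upper tails for long cycles and other large subgraphs of a random graph.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, with the sharp constant, the logarithm of the probability that the number of $k$-cycles in $G(n,p)$ exceeds its mean by a fixed factor, for every growing length $k\le n$ and all $\log n\ll np\le n/2$. For $n^{-1/(25\Delta)}\le p\le 1/2$ we do the same for every graph of maximum degree $\Delta$ with a growing number of vertices of that degree, spanning graphs included. Here the answer depends only on the degree sequence. The proofs start from a deviation inequality for polynomials of arbitrary degree with nonnegative coefficients.
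\end{abstract}

\section{Introduction and main results.}

The upper tail of the number of $k$-cycles in a random graph is well understood when $k$ is fixed. In this paper we find its logarithmic asymptotics when $k$ grows with $n$ at any rate, up to Hamilton cycles. We also treat general large graphs of bounded degree. These counts are polynomials of unbounded degree, so we begin with an inequality suited to such polynomials.

Let $x\in\{0,1\}^m$ have independent coordinates with mean $p$, and identify $x$ with its support. Consider
$$
Z(x)=\sum_{|C|\le h}\alpha_C\prod_{i\in C}x_i,\qquad \alpha_C\ge 0.
$$
We write $\p_U$ and $\E_U$ for probability and expectation given $U\subseteq x$. A family of sets is \emph{decreasing} if it is closed under taking subsets.

\begin{theorem}
Let $\G$ be a decreasing family, $q\ge1$ an integer, $A>0$ and $b\ge 0$. If
\begin{equation}\label{local}
(\E_U Z)\,\p_U(\G)^{1/q}\le Ae^{b|U|}\quad\mbox{whenever }|U|\le qh,
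\end{equation}
then for every $t$,
$$
\p\bigl(Z\ge Ae^t,\ x\in\G\bigr)\le \exp\bigl(-qt+bhq^2/2\bigr).
$$
\end{theorem}

For $q$ close to $t/(bh)$ this is a Gaussian tail bound for $\log Z$. Theorem 1 refines the moment argument of \cite{JOR} and its truncated form in \cite{HMS}. The factor $\p_U(\G)^{1/q}$ lets us disregard the sets $U$ that make $\G$ unlikely, and not only those outside $\G$. This is what gives sharp constants below.

Now let $Z$ be the number of copies in $G=G(n,p)$ of a graph $H=H_n$ with $k\le n$ vertices, none isolated, and $h$ edges. Fix $\delta>0$ and put
$$
\theta=\log(1+\delta),\qquad d=np,\qquad \ell=\log(1/p).
$$
For the cycle $H=C_k$ there are three ways to make $Z$ large.

The first is to add edges everywhere. The total number of edges makes $\log (Z/\E Z)$ behave like a Gaussian variable with mean $-\sigma^2/2$ and variance $\sigma^2$. The logarithmic cost of gaining a factor $e^g$ is then $\Gamma(g)$, where
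$$
\sigma^2=\frac{2h^2(1-p)}{n^2p},\qquad \Gamma(g)=\frac{(g+\sigma^2/2)^2}{2\sigma^2}.
$$
The second is to plant a clique on slightly more than $d$ vertices, at cost $d^2\ell/2$.

The third is to plant stars. Let $\N=(N_1,\ldots,N_s)$, $s\ge0$, be a family of subsets of $\{1,\ldots,n\}$, thought of as the sets of leaves. Put
$$
D=\min\bigl(n,\,d\sqrt{n/k}\bigr),\quad \lambda=\log(D/d),\quad
v(\N)=\Bigl|\bigcup_i N_i\Bigr|,\quad e(\N)=\sum_i|N_i|,
$$
$$
\cost(\N)=\lambda\, v(\N)+\ell\,\bigl(e(\N)-v(\N)\bigr).
$$
A \emph{chain} of length $r\ge1$ is a sequence of distinct indices $i_1,\ldots,i_r$. Its weight is
$$
\frac{k}{nd^{2r}}\,|N_{i_1}|\,|N_{i_1}\cap N_{i_2}|\cdots|N_{i_{r-1}}\cap N_{i_r}|\,|N_{i_r}|.
$$
Let $\gain(\N)$ be the logarithm of the sum, over all collections of pairwise disjoint chains, of the product of their weights. The empty collection contributes $1$. Our main result says that these three mechanisms account for the whole upper tail.

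\begin{theorem}
Let $H=C_k$ with $k\to\infty$ and $k\le n$, and let $\log n\ll np\le n/2$. Then
$$
-\log\p\bigl(Z\ge(1+\delta)\E Z\bigr)=(1+o(1))\Phi+O(1),
$$
where
$$
\Phi=\min\Bigl\{\Gamma(0)+\frac{d^2\ell}{2},\ \
\min_{g\ge 0,\ g+\gain(\N)\ge\theta}\bigl(\Gamma(g)+\cost(\N)\bigr)\Bigr\}.
$$
\end{theorem}

To read this formula, suppose first that $p\to0$ and $k\ll n\sqrt p$. Then
$$
\Phi\asymp\min\Bigl\{\frac{n^2p}{k^2},\ \ d^2\ell,\ \ \max\Bigl(\frac{d^2\ell}{k},\ d\ell\sqrt{n/k}\Bigr)\Bigr\}.
$$
Away from the transitions between these four terms, $\Phi$ is asymptotic to
$$
\frac{\theta^2n^2p}{4k^2},\qquad \frac{d^2\ell}{2},\qquad \frac{\theta d^2\ell}{k},\qquad
c(\delta)\,d\sqrt{n/k}\,\log\frac nk
$$
respectively, where $c(\delta)=\frac12\min\{\sum y_i: y_i\ge0,\ \prod(1+y_i^2)\ge1+\delta\}$. At $k\asymp n\sqrt p$ the event is no longer rare. For $k\gg n\sqrt p$ it becomes rare again, and $\Phi\sim k^2/(4n^2p)$.

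For example, let $p=n^{-3/5}$. The optimal structure is a clique up to $k\approx n^{1/5}$, a bounded number of stars up to $k\approx n^{1/3}$, and a surplus of edges after that.

For larger $p$ the shape of $H$ hardly matters. Let
$$
\Lambda=\sum_{v\in V(H)}p^{-\deg_H v}.
$$

\begin{theorem}
Fix $\Delta\ge1$ and let $n^{-1/(25\Delta)}\le p\le1/2$. Suppose that $H$ has maximum degree $\Delta$ and $\Lambda p^\Delta\to\infty$. Then
$$
-\log\p\bigl(Z\ge(1+\delta)\E Z\bigr)=(1+o(1))\min_{0\le y\le\theta}
\Bigl(\Gamma(\theta-y)+\frac{y\,n^2\ell}{\Lambda}\Bigr)+O(1).
$$
\end{theorem}

The condition on $\Lambda$ holds whenever the number of vertices of degree $\Delta$ tends to infinity. Thus Theorem 3 covers perfect matchings, clique factors, grids, powers of Hamilton cycles and all large $\Delta$-regular graphs.

For fixed $k$, Panchenko \cite{Pan} proved an upper tail bound with exponent of order $d^2/\log\log d$ when $d\ge C(k)\log n$. Janson, Oleszkiewicz and Ruci\'nski \cite{JOR} found the exponent for every fixed graph up to a factor $\ell$. The correct order was obtained for triangles in \cite{Cha,DK} and for fixed cycles in \cite{Raz}. The sharp constant for fixed cycles is the outcome of \cite{CD,BGLZ,CoD,Aug,HMS,BB}; see \cite{CHMS} for recent progress on fixed irregular graphs. Among the terms above, $d^2\ell/2$ and $\theta d^2\ell/k$ agree with the large $k$ limits of those results. The other regimes have no counterpart for fixed $k$ and $\delta$, although Gaussian and localized mechanisms also compete in moderate deviations for arithmetic progressions \cite{HMS2}.

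For growing subgraphs, normal and log-normal limit laws are known \cite{Jan,GS}, but we know of no earlier determination of the upper tail in this generality. We do not treat $np=O(\log n)$. The exponent $1/(25\Delta)$ in Theorem 3 is not optimal, though Theorem 2 shows that some restriction of this kind is necessary.

\section{Proof of Theorem 1.}

For sets $C_1,\ldots,C_q$ write $U_j=C_1\cup\ldots\cup C_j$. Since $\G$ is decreasing, $\p_{U_q}(\G)\le\p_{U_{j}}(\G)$ for $j\le q$. Therefore
$$
\E[Z^q1_\G]=\sum_{C_1,\ldots,C_q}p^{|U_q|}\,\p_{U_q}(\G)\prod_{j=1}^q\alpha_{C_j}
\le\sum_{C_1,\ldots,C_q}\ \prod_{j=1}^q\alpha_{C_j}\,p^{|C_j\setminus U_{j-1}|}\,\p_{U_{j-1}}(\G)^{1/q}.
$$
Sum over $C_q$, then over $C_{q-1}$, and so on. By (\ref{local}), the sum over $C_j$ is at most $Ae^{bh(j-1)}$. Hence $\E[Z^q1_\G]\le A^qe^{bhq^2/2}$, and Markov's inequality finishes the proof.
\qed

We now put Theorem 1 in the form in which it will be applied. From here on we assume the hypotheses of Theorem 2 or Theorem 3, so that $k\asymp h\to\infty$ and $d\gg\log n$. We pass to subsequences freely. Constants in $\lesssim$ and $O(\cdot)$ may depend on $\Delta$, $\delta$ and other fixed parameters, except that those in $O(\eta)$ and $O(\sqrt\eta)$ do not depend on $\eta$. We fix a sequence $\xi\to0$ such that $\xi^{10}\ge\max(1/h,(\log n)/d)$, and also $\xi^{10}\ge1/\ell$ if $p\to0$.

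Let $X=Z/\E Z$ and $\rho(U)=\E_UX$. If $\varphi$ is a uniformly random injection of $V(H)$ into $V(G)$, then
\begin{equation}\label{rho}
\rho(U)=\E\, p^{-e(\varphi(H)\cap U)}=\sum_{F\subseteq H}\Bigl(\frac1p-1\Bigr)^{e(F)}\frac{\inj(F,U)}{(n)_{v(F)}}.
\end{equation}
Here $F$ ranges over sets of edges, viewed as graphs without isolated vertices, and $\inj$ counts injective homomorphisms.

Two facts about such sums will be used repeatedly. If each term is at most a product of nonnegative weights of the components of $F$, then the sum is at most the exponential of the total weight of the connected subgraphs. Also, each vertex of $H$ lies in at most $C^v$ connected subgraphs with $v$ vertices, where $C=C(\Delta)$. We also need Finner's inequality \cite{Fin}.

\begin{proposition}
Let $f_i\ge0$ be functions of independent random variables and let $w_i\ge0$. Suppose that, for each variable, the weights $w_i$ of the functions depending on it sum to at most $1$. Then $\E\prod f_i^{w_i}\le\prod(\E f_i)^{w_i}$.
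\end{proposition}

In the next two lemmas $\sigma\to0$ and $1\ll R\lesssim\sigma^{-2}\asymp nd/h^2$. Let $\psi(j)=j\log(j/d)-j+d$ for $j\ge(1+\xi)d$, and $\psi(j)=0$ otherwise. Let $\D$ be the decreasing family of graphs with $\sum_v\psi(\deg v)\le8R$.

\begin{lemma}
We have $\p(G\notin\D)\le2e^{-2R}$. Every graph in $\D$ satisfies
\begin{equation}\label{deg}
\sum_{v:\,\deg v\ge2d}\deg v\lesssim R,\qquad \sum_v\bigl(\deg v-(1+\xi)d\bigr)_+\lesssim R/\xi.
\end{equation}
\end{lemma}
\proof
By Chernoff's bound, $\p(\deg v\ge j)\le e^{-\psi(j)}$. Hence $\E e^{\psi(\deg v)/2}\le1+ne^{-\xi^2d/6}\le1+1/n$. Each edge affects two degrees, so Proposition 1 gives $\E\exp(\frac14\sum_v\psi(\deg v))\le2$. This proves the first claim. For the second, $\psi(j)\gtrsim j$ when $j\ge2d$, and $\psi(j)\ge\xi(j-d)/3$ when $j\ge(1+\xi)d$.
\qed

\begin{lemma}
Let $S$ be a set of $o(\xi n)$ vertices, and condition on the set of edges of $G$ meeting $S$ being $B$, where $e(B)\lesssim nd/h$. Let $\G$ be a decreasing family of graphs $U$ on the other vertices, all with $B\cup U\in\D$. Let $1\le q\lesssim\sigma^{-2}$ be an integer and $0\le y\lesssim1$. Suppose that, uniformly over $U\in\G$ with $e(U)\le qh$,
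\begin{equation}\label{key}
\log\rho(B\cup U)\le y+(1+o(1))\frac{\sigma^2e(U)}{h}+O(\sqrt V)+o(1),
\end{equation}
where
$$
V=\frac{h}{nd^2}\sum_{v\notin S}\min(\deg_{B\cup U}v,\,2d)^2.
$$
Then the conditional probability that $X\ge e^\theta$ and $G-S\in\G$ is at most
$$
\exp\bigl(-q(\theta-y)+\sigma^2q^2/2+o(q)\bigr).
$$
\end{lemma}
\proof
We check (\ref{local}) with $A=e^{y+o(1)}\E Z$ and $b=(1+o(1))\sigma^2/h$. It is trivial for $U\notin\G$, so let $U\in\G$. Since $e(B\cup U)\lesssim nd/h$, we have $V\lesssim1$, and then $\rho(B\cup U)\lesssim1$ by (\ref{key}).

Let $I$ be the set of $v\notin S$ with $\deg_{B\cup U}v\ge6\xi d$. If $|I|\le\xi n/h$, then $V\lesssim\xi$, and (\ref{local}) follows from (\ref{key}).

Otherwise, note that under $\p_U$ each vertex of $I$ has expected degree at least $(1+2\xi)d$. The total degree of $I$ is a sum of independent variables with values in $[0,2]$. On $\D$ it is at most $(1+\xi)d|I|+O(R/\xi)\le(1+3\xi/2)d|I|$. Chernoff's bound gives $\p_U(\G)\le\exp(-c\xi^3nd/h)$. Thus $\p_U(\G)^{1/q}\le\exp(-c'\xi^3h)=o(1)$, and (\ref{local}) holds again.
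\qed

\section{Adding edges and stars.}

\begin{lemma}
Let $J$ be the number of edges shared by $\varphi(H)$ and a fixed copy of $H$. If $p_1=(1+o(1))p$, then $\E p_1^{-J}\le\exp((1+o(1))\sigma^2+o(1))$. In particular, this bound holds for $\E X^2=\E p^{-J}$.
\end{lemma}
\proof
For fixed $z\ge1$ put
$$
\Xi(z)=\sum_{F\subseteq H}(1/p_1-1)^{e(F)}(z/n)^{v(F)}\inj(F,H).
$$
Single edges have total weight $(1+o(1))z^2\sigma^2$. For a cycle, the longer paths have total weight $O(\sigma^2/d)$, and the whole cycle has weight $o(1)$. In the setting of Theorem 3, the connected subgraphs with at least three vertices have total weight at most $k^2\sum_{v\ge3}(C/(np^{\Delta/2}))^v=o(\sigma^2)$. In both cases $\log\Xi(z)\le(1+o(1))z^2\sigma^2+o(1)=o(n)$.

For $v\le n$ and fixed $\eta>0$ we have $n^v/(n)_v\le e^{v^2/n}\le e^{\eta v}+e^{2v-\eta n}$. By (\ref{rho}), $\E p_1^{-J}\le\Xi(e^\eta)+e^{-\eta n}\Xi(e^2)$. Let $\eta\to0$.
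\qed

We will use the standard moderate deviation estimate for a binomial variable $Y$ with variance $\tau^2\to\infty$: for $0\le z=o(\tau)$,
\begin{equation}\label{md}
\p(Y\ge\E Y+z\tau)\ge\exp\bigl(-(1+o(1))z^2/2-O(1)\bigr).
\end{equation}

\begin{lemma}
We have $-\log\p(X\ge e^\theta)\le(1+o(1))\Gamma(\theta)+O(1)$, with equality if $\sigma\gtrsim1$.
\end{lemma}
\proof
As in \cite{Jan}, we condition on the number of edges $m=Np(1+u)$, where $N=\binom n2$. We have $\E[X\mid m]=(m)_h/((N)_hp^h)$. Since $h=o(Np)$, for $u=o(1)$ this gives
$$
\log\E[X\mid m]=(1+o(1))hu-(1+o(1))\sigma^2/2.
$$
For such $m$, Lemma 3 gives
$$
\frac{\E[X^2\mid m]}{\E[X\mid m]^2}\le
\frac{(m)_{2h}\,(N)_h^2}{(N)_{2h}\,(m)_h^2}\ \E\Bigl(\frac{N}{m-2h}\Bigr)^{J}\le e^{o(\sigma^2)+o(1)},
$$
because the fraction in front of the expectation is $e^{-(1+o(1))\sigma^2}$.

Choose $m$ so that $hu=(1+\eta)(\theta+\sigma^2/2)+o(1)$. Then $u=o(1)$ and $\E[X\mid m]\ge e^{\theta(1+\eta/2)}$. By the Paley--Zygmund inequality, $\p(X\ge e^\theta\mid m)\ge e^{-o(\sigma^2)-O(1)}$. This probability increases with $m$, so (\ref{md}) and $\eta\to0$ give the first claim.

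The reverse inequality is trivial if $\sigma\asymp1$. If $\sigma\to\infty$, then $p\to0$, and for all $u\le\eta$,
$$
\E[X\mid m]\le\exp\Bigl(hu-\binom h2\Bigl(\frac1m-\frac1N\Bigr)\Bigr)\le e^{hu-(1-2\eta)\sigma^2/2}.
$$
Since $\p(X\ge1\mid m)\le\E[X\mid m]^{1/2}$, we get
$$
\p(X\ge1)\le\p(u>\eta)+e^{-(1-2\eta)\sigma^2/4}\,\E e^{hu/2}.
$$
Here $\E e^{hu/2}\le e^{(1+o(1))\sigma^2/8}$, while $\p(u>\eta)\le e^{-c\eta^2Np}$ and $Np\gg\sigma^2$. Finally, $\Gamma(\theta)\sim\sigma^2/8$.
\qed

If $\sigma\gtrsim1$, the rates in Theorems 2 and 3 lie between $\Gamma(0)$ and $\Gamma(\theta)=\Gamma(0)+O(1)$. So Lemma 4 proves both theorems in this case. \emph{From now on $\sigma\to0$.} Then $k=o(n)$, and we replace $\Gamma(g)$ by $g^2/(2\sigma^2)$, which changes the rates by $O(1)$.

Let $S$ be a set of $o(n)$ vertices and $B$ a set of edges between $S$ and its complement. Let $\pi(B)$ be the probability that $G$ contains a copy of $B$ in which $S$ is fixed. Let $\rho_j(B)$ be the contribution to $\E p^{-e(\varphi(H)\cap B)}$ of those $\varphi$ that use at most $j$ vertices of $S$ and map all edges at these vertices into $B$.

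\begin{lemma}
Fix $j$ and $\eta>0$. If $0\le g\lesssim1$ and $e^g\rho_j(B)\ge e^{\theta+\eta}$, then
$$
\p(X\ge e^\theta)\ge\pi(B)\exp\Bigl(-(1+o(1))\frac{g^2}{2\sigma^2}-O(h\ell)\Bigr).
$$
\end{lemma}
\proof
Condition on the edges meeting $S$, assumed to contain a copy of $B$. Condition also on the number of edges of $G-S$, assumed to be at least $1+g/h$ times its mean. These two events are independent. Any $h'=h-O(1)$ given edges outside $S$ are then present with probability at least $(1-o(1))e^gp^{h'}$. So the conditional mean of $X$ is at least $(1-o(1))e^{\theta+\eta}$. Since $X\le p^{-h}$, the conditional probability of $X\ge e^\theta$ is $\gtrsim p^h$. Now use (\ref{md}).
\qed

\section{Proof of Theorem 2.}

Write $\Phi(\theta)$ for the rate, and put
$$
R=\Phi(\theta),\qquad D_0=d\sqrt{n/k},\qquad D_1=D_0^2/D=\max(D_0,\,d^2/k).
$$
Since $\sigma\to0$, we have $k\le n\sqrt p$, and hence $\ell/4\le\lambda\le\ell$.

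We begin with some properties of $\Phi$. Let $\N$ be a family with $\cost(\N)\le d^2\ell/2$. Consider the symmetric matrix $C$ with zero diagonal and $C_{ij}=|N_i\cap N_j|/d^2$. Its row sums are at most $(e(\N)-v(\N))/d^2\le1/2$. Therefore, if $e(\N)\le zD_1$, the chains of length $r$ have total weight at most
\begin{equation}\label{chains}
2^{1-r}\sum_i|N_i|^2/D_0^2\le2^{1-r}(z+z^2).
\end{equation}
In particular, $\gain(\N)\le2(z+z^2)$.

Conversely, for fixed $0<y\le1$, adding $\lceil3D_0^2/D^2\rceil$ sets of size $\lfloor\sqrt yD\rfloor$ to any family raises its gain by at least $y$ and its cost by at most $4\sqrt y\,\ell D_1$. It follows that
\begin{equation}\label{Phi}
R\asymp\min(\sigma^{-2},\,d^2\ell,\,\ell D_1),\qquad \Phi(\theta\pm\eta)=(1+O(\sqrt\eta))R.
\end{equation}
For the second claim, if $\min(\sigma^{-2},\ell D_1)$ exceeds a large multiple of $d^2\ell$, then $\Phi=d^2\ell/2$ near $\theta$. Otherwise we raise $g$ or add stars, whichever is cheaper.

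If $p$ is bounded away from zero, then $\sigma^{-2}\ll\min(d^2\ell,\ell D_1)$, so $R\sim\theta^2/(2\sigma^2)$. This case is contained in Theorem 3, whose proof does not use this section. \emph{We therefore assume that $p\to0$.}

A family with $e(\N)\lesssim D_1$ has at most $s\lesssim\xi^{-1}\max(1,np^2/k)$ sets of size at least $\xi D$. Such an $s$ satisfies
\begin{equation}\label{few}
s=o(d),\qquad sk=o(n).
\end{equation}
Note also that $\xi D\gg d$ and $\log(\xi D/d)\sim\lambda$.

\medskip\noindent{\bf The lower bound on the probability.}
Fix a small $\eta>0$ and consider an optimal choice in the definition of $\Phi(\theta+3\eta)$. We show that $\p(X\ge e^\theta)\ge\exp(-(1+O(\sqrt\eta))R)$.

Suppose first that the clique is optimal. Then $d^2\ell\lesssim nd/k^2$, so $kd=o(n)$. Put $t=\lceil\eta d\rceil$ and $m=\lceil(1+3\eta)d\rceil+2$. If $k\le2t$, a clique on $m$ vertices already contains $(m)_k/(2k)\ge(1+\eta)^k\E Z$ cycles.

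If $k>2t$, set $m$ vertices aside. By Lemma 3, with probability $1-o(1)$ the rest of $G$ contains at least half of its expected number of $(k-t)$-cycles. Some edge $uv$ lies in a proportion at least $n^{-2}$ of them. With conditional probability $p^{\binom m2+2m}$, the reserved vertices form a clique together with $u$ and $v$. Replacing $uv$ by a path through $t$ reserved vertices gives
$$
Z\ge (m)_t\,n^{-2}\,\frac{(n-m)_{k-t}\,p^{k-t}}{4k}\gtrsim(1+\eta)^tn^{-2}\,\E Z\gg\E Z,
$$
since $d\gg\log n$. In both cases the cost is $(1+O(\eta))d^2\ell/2$.

Suppose next that a pair $(g,\N)$ is optimal. If $\ell D_1\gg R$, then $\gain(\N)=o(1)$ by (\ref{chains}), and Lemma 4 suffices. Otherwise $\ell D_1\asymp R\lesssim nd/k^2$. This forces $k\lesssim n^{1/3}$, and so $k\ell=o(R)$.

Delete the sets smaller than $\xi D$. To see that the gain changes by $o(1)$, let $a=(|N_i|)_i$ and $z=(I-C)^{-1}a$. Then $\|z\|_1\le2e(\N)\lesssim d^2$, so $z_i\le a_i(1+\|z\|_1/d^2)\lesssim a_i$. The chains through $i$ have total weight at most $z_i^2/D_0^2$. Summed over the deleted sets, this is $O(\xi)$.

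Now (\ref{few}) holds. Lowering all the numbers $|N_i|$ and $|N_i\cap N_j|$ by $O(s)$ changes $a$ by a factor $1+o(1)$ and the row sums of $C$ by $o(1)$. Hence it changes the gain by $o(1)$. We may thus assume that the sets $N_i$ avoid a set $S$ of $s$ vertices. Let $B$ join the $i$th vertex of $S$ to $N_i$.

A collection of $c$ disjoint chains with at most $j$ indices in total can be laid out on disjoint arcs of $C_k$ in $(1-o(1))k^c$ ways. Choosing distinct vertices from the relevant sets loses $O(1)$ from each set size. The rest of the cycle avoids $S$ with probability $1-o(1)$. By (\ref{chains}), the collections with more than $j$ indices contribute $O((2/3)^j)$ to $e^{\gain(\N)}$. Hence $\log\rho_j(B)\ge\gain(\N)-\eta$ for a large fixed $j$.

To estimate $\pi(B)$, split the vertices outside $S$ into $v(\N)\lesssim D$ groups of size $\gtrsim n/D=e^{\ell-\lambda}$. A given group contains a vertex joined to $i\ge1$ prescribed vertices of $S$ with probability $\gtrsim e^{-\lambda}p^{i-1}$. Thus $\pi(B)\ge\exp(-(1+o(1))\cost(\N))$, and Lemma 5 completes the lower bound.

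\medskip\noindent{\bf The structure of sparse subgraphs.}
For the upper bound we must control $\rho(U)$ for subgraphs $U$ of $G$ with up to $M\asymp kR$ edges. The next lemma splits such a graph into a dense part, a star forest and a part of small norm. Sorting edges by the product of their degrees follows \cite{HMS,BB}, and the eigenvalue bound is in the spirit of \cite{HSF}. We identify graphs with their adjacency matrices.

\begin{lemma}
Fix $0<\gamma<1$ and let $M\lesssim kR$. There is a decreasing family $\K$ with $\p(G\notin\K)\le\exp(-(\gamma-o(1))d^2\ell/2)$ such that the edges of every $U\in\D\cap\K$ with $e(U)\le M$ split into graphs $K,T,L$ with the following properties.
\begin{enumerate}
\item[(a)] $e(K)\le d^2$ and $\|K\|\le\sqrt\gamma\,d+2$.
\item[(b)] $T$ is a union of disjoint stars and $e(T)\lesssim d^2\ell$. Its leaves meet no edge of $K$ and have degree less than $2d$ in $U$.
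\item[(c)] $\|L\|=o(d/\sqrt\ell)$, and $o(d^3)$ edges of $L$ join two leaves of $T$.
\end{enumerate}
\end{lemma}
\proof
Put $a=\xi d/\ell$. We define $\K$ by two conditions.

The first is that every subgraph with minimum degree at least $a$ and at most $M$ edges has at most $5d^2$ edges. By (\ref{Phi}), $M\lesssim\min(kd^2\ell,nd/k)$, so $Mp\lesssim d^2\sqrt{p\ell}$. A subgraph of this kind with $v$ vertices and $m$ edges has $v\le2m/a\le2M/a$. The expected number of such subgraphs is at most
$$
n^v(3vp/a)^m\le p^{-o(m)}(6Mp/a^2)^m\le p^{m/4}.
$$
So the first condition fails with probability at most $p^{d^2}$.

For the second condition, call a triple $(W,K,\kappa)$ \emph{admissible} if:
\begin{itemize}
\item $W$ is a set of at most $d\ell/\xi^2$ vertices that meets every edge of the graph $K$;
\item every vertex of $K$ outside $W$ has degree at least $2$;
\item $\kappa:W\cup V(K)\to\{1,\ldots,n\}$ has sum at most $d^2\ell^2$, and $\kappa(u)\kappa(w)\ge d^2/\ell^2$ for every edge $uw$ of $K$.
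\end{itemize}
Write $m=e(K)$ and $v=|V(K)\setminus W|$, so that $m\ge2v$. We require that $m-v\le\gamma d^2/2$ for every admissible triple in which $K$ is a subgraph of the given graph.

There are $e^{o(d^2\ell)}$ choices of $W$ and of $\kappa$ on $W$. Once $\kappa$ is fully known, at most $d^2\ell^6$ pairs can be edges of $K$. We use $\binom Nj\le z^{-j}e^{Nz}$ with $z=p$ and $z=p^\eta$, for fixed $\eta>0$. The expected number of triples in $G$ with given $m$ and $v$ is then at most
$$
e^{o(d^2\ell)}\binom nv\binom{\lfloor d^2\ell^2\rfloor}{v}\binom{\lfloor d^2\ell^6\rfloor}{m}p^m
\le e^{o(d^2\ell)}p^{m-v-\eta(m+v)}\le e^{o(d^2\ell)}p^{(1-3\eta)(m-v)}.
$$
Summing over $m,v$ and letting $\eta\to0$ gives the bound on $\p(G\notin\K)$.

Now take $U$ as in the statement. Its \emph{core} is its largest subgraph of minimum degree at least $a$. Let $W$ consist of the vertices of the core and the vertices of degree at least $2d$. Let $J$ consist of the edges of the core and the edges at vertices of degree at least $2d$. By (\ref{deg}) and the first condition, $e(J)\lesssim d^2\ell$ and $|W|\lesssim d\ell/\xi$.

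The graph $U\setminus J$ has maximum degree below $2d$ and no subgraph of minimum degree at least $a$. It can therefore be oriented with out-degrees below $a$, which gives $\|U\setminus J\|\le2\sqrt{2ad}$.

Let $\kappa$ be the degree in $J$. The edges $uw$ of $J$ with $\kappa(u)\kappa(w)<d^2/\ell^2$ form a graph of norm at most $d/\ell$, by Schur's test with the vector $\sqrt\kappa$. Let $L$ consist of these edges and $U\setminus J$. Then $\|L\|=o(d/\sqrt\ell)$.

Let $T$ consist of the edges of $U\setminus L$ with an endpoint outside $W$ of degree one in $U\setminus L$; these endpoints are the leaves. Let $K$ be the rest. Every edge of $J$ meets $W$, so (b) holds. Edges between leaves lie in $U\setminus J$, so there are at most $a\,e(T)\lesssim\xi d^3$ of them. This proves (c).

The triple $(W,K,\kappa)$ is admissible, so $e(K)\le2(m-v)\le\gamma d^2$. Every row sum of $K^2-2K$ is at most
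$$
\sum_w(\deg_Kw-2)_+\le2(m-v)\le\gamma d^2.
$$
Pairing with a nonnegative top eigenvector of $K$ gives $\|K\|^2-2\|K\|\le\gamma d^2$, and (a) follows.
\qed

The stars in $T$ may have norm larger than $d$, so we cannot simply replace paths by walks. Put $\mu=(n-k)p\sim d$. For $U$ as in Lemma 6, let $f$ be its vector of degrees, and let
$$
\Pi(u,w)=\sum_{P}\mu^{-e(P)},
$$
where $P$ ranges over the self-avoiding paths from $u$ to $w$ in $U$, including the trivial path if $u=w$.

\begin{lemma}
We have $\inj(C_k,U)=o(\mu^k)$ and $\langle f,\Pi f\rangle\lesssim\|f\|^2$. If all degrees of $U$ are $O(d^2)$, then $\|\Pi\|\lesssim1$.
\end{lemma}
\proof
Here $T$ denotes the matrix of steps from a center to one of its leaves. In a self-avoiding path, a $T$-step is either last or followed by an $L$-step. A $T^\top$-step is either first or preceded by an $L$-step. Apart from these two possible end steps, the path therefore splits into blocks counted by the symmetric matrix
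$$
Q=\frac{K+L}{\mu}+\frac{TL+LT^\top}{\mu^2}+\frac{TLT^\top}{\mu^3}.
$$
By Lemma 6, the Frobenius norm of $TL$ is at most $\sqrt{e(T)}\,\|L\|=o(d^2)$, and the entries of $TLT^\top$ sum to $o(d^3)$. Hence $\|Q\|\le\sqrt\gamma+o(1)$. Entrywise,
$$
\Pi\le(I+T^\top/\mu)(I-Q)^{-1}(I+T/\mu).
$$
Leaves have degree below $2d$, so $Tf\le2df$ entrywise. This gives $\langle f,\Pi f\rangle\lesssim\|f\|^2$. If all degrees are $O(d^2)$, then $\|T\|\lesssim d$, and so $\|\Pi\|\lesssim1$.

A $k$-cycle splits into at least $k/3$ blocks, after a rotation by at most two steps. Since $\operatorname{tr}K^4\lesssim d^4$ and $\operatorname{tr}L^4\le2M\|L\|^2\lesssim kd^4$, we have $\operatorname{tr}Q^4\lesssim k$. Thus
$$
\mu^{-k}\inj(C_k,U)\le3\sum_{j\ge k/3}\operatorname{tr}Q^j\lesssim k\sum_{j\ge k/3}\|Q\|^{j-4}=o(1).
$$
\qed

\noindent{\bf The upper bound on the probability.}
Fix $\gamma<1$ and a small $\eta>0$. For a graph in $\D$, let $S$ be its set of vertices of degree at least $\xi D$, and $B$ its set of edges meeting $S$. Let $\N=(N_i)_{i\in S}$, where $N_i$ is the set of neighbors of $i$ outside $S$.

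We have $\psi(j)\gtrsim j\ell$ for $j\ge\xi D$, and $j^2/\psi(j)\lesssim\xi D/\ell$ for $2d\le j<\xi D$. By (\ref{Phi}),
\begin{equation}\label{hubs}
\sum_{i\in S}\deg i\lesssim\frac R\ell\lesssim\min(d^2,D_1),\qquad
\sum_{v\notin S,\ \deg v\ge2d}(\deg v)^2\lesssim\xi D_0^2.
\end{equation}
In particular, $s=|S|$ satisfies (\ref{few}).

Fix such a pair $(S,B)$. Let $\G$ be the decreasing family of graphs $U$ on the complement of $S$ for which $B\cup U\in\D\cap\K$ and all vertices outside $S$ have degree below $\xi D$ in $B\cup U$. Here $\K$ comes from Lemma 6 with $M=3kR/\eta$.

\begin{lemma}
If $\cost(\N)\le d^2\ell/2$ and $q\le2R/\eta$, then (\ref{key}) holds with $y=\gain(\N)$.
\end{lemma}
\proof
We apply Lemma 7 to $B\cup U$. Write its degree vector as $f=f_S+f_0$, where $f_S$ is the part on $S$. By (\ref{hubs}), and since $V\lesssim1$,
$$
\|f_0\|^2\lesssim(V+\xi)D_0^2,\qquad\|f\|\lesssim D_0.
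$$

The term $F=C_k$ in (\ref{rho}) is $o(1)$ by Lemma 7. Any other $F$ is a union of arcs of the oriented cycle. An injection maps these to vertex-disjoint directed paths. The paths, together with the starting positions of the arcs, determine $F$ and the injection. Thus
\begin{equation}\label{paths}
\rho(B\cup U)\le o(1)+\sum_{\mathcal P}\prod_{P\in\mathcal P}w(P),\qquad w(P)=\frac{k}{n-k}\,\mu^{-e(P)},
\end{equation}
where $\mathcal P$ ranges over collections of vertex-disjoint nontrivial directed paths in $B\cup U$. Single edges have total weight $(1+o(1))\sigma^2e(U)/k+o(1)$.

For a longer path $P$, let $P'$ be obtained by removing its first and last edges. Call $P$ \emph{alternating} if $P'$ begins and ends in $S$ and alternates between $S$ and its complement. The vertices of $P'$ in $S$ then form a chain.

Since $\deg i\le|N_i|+s=(1+o(1))|N_i|$, the alternating paths over a chain of length $r$ have total weight at most $(1+o(1))^r$ times the weight of that chain. Disjoint paths give disjoint chains. By (\ref{chains}), collections of alternating paths contribute a factor at most $e^{\gain(\N)+o(1)}$ to (\ref{paths}).

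It remains to show that the other paths with at least two edges have total weight $O(\sqrt V)+o(1)$. This weight is $\lesssim\Sigma/D_0^2$, where $\Sigma$ is the sum of $f(u)f(w)\mu^{-e(P')}$ over the corresponding paths $P'$, with ends $u$ and $w$.

If $S$ is empty, Lemma 7 gives $\Sigma\lesssim\|f_0\|^2$. Otherwise all degrees are $O(d^2)$ by (\ref{hubs}), so $\|\Pi\|\lesssim1$. There are three kinds of paths $P'$.

Those with an end outside $S$ contribute at most $2\langle f_0,\Pi f\rangle\lesssim\|f_0\|\|f\|$.

Those with an edge inside $S$ contribute $\lesssim(s/d)\|f\|^2=o(D_0^2)$.

Each remaining path starts in $S$ and alternates until it first uses an edge $uu'$ with both ends outside $S$. The row sums of $C$ are at most $1/2$. So the initial segments ending at $u$, weighted by $f$ at their starting point and summed over all $u$, have weight at most
$$
\mu^{-1}\sum_{r\ge0}\bigl\|(d^2C/\mu^2)^rf_S\bigr\|_1\cdot\max_{i\in S}|N_i|.
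$$
For a single $u$ the last factor is absent, because each $i\in S$ has at most one edge to $u$. Thus each $u$ receives weight $\lesssim\|f_S\|_1/d\lesssim d$. After the step $uu'$, the vertex $u'$ receives weight $\lesssim f_0(u')$. These paths therefore contribute $\lesssim\langle f_0,\Pi f\rangle\lesssim\|f_0\|\|f\|$.
\qed

Let $\p(S,B)$ be the probability that the edges of $G$ meeting $S$ are exactly $B$. We claim that, summed over the pairs above,
\begin{equation}\label{sum}
\sum_{S,B}\p(S,B)\,e^{(1-\eta)\cost(\N)}\le e^{o(R)}.
\end{equation}
By (\ref{hubs}), $sD\lesssim R/\xi$, so there are $e^{o(R)}$ choices of $S$. For fixed $S$, the cost is a sum of independent terms, one for each vertex outside $S$. A vertex with $j\ge1$ neighbors in $S$ contributes $\lambda+\ell(j-1)$. So the sum over $B$ is at most
$$
\Bigl(1+e^{(1-\eta)(\lambda-\ell)}\bigl((1+p^\eta)^s-1\bigr)\Bigr)^n\le\exp\bigl(2sDe^{-\eta\lambda}\bigr)=e^{o(R)}.
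$$
The inequality is immediate if $D=n$, since then $\lambda=\ell$. If $D<n$, it holds because $s\lesssim1/\xi$, so that $sp^\eta=o(1)$. This proves (\ref{sum}).

Let $e^{-r(S,B)}$ be the conditional probability that $X\ge e^\theta$ and $G-S\in\G$. We show that
\begin{equation}\label{final}
\cost(\N)+r(S,B)\ge\Phi(\theta-\eta)-o(R).
\end{equation}
This is clear if $\cost(\N)>d^2\ell/2$, or if $y=\gain(\N)\ge\theta-\eta$. Otherwise apply Lemmas 2 and 8 with $q=\lfloor\min((\theta-y)/\sigma^2,\,2R/\eta)\rfloor$. They give
$$
r(S,B)\ge\min\Bigl(\frac{(\theta-y)^2}{2\sigma^2},\,R\Bigr)-o(R),
$$
and (\ref{final}) follows from the definition of $\Phi$.

Combining (\ref{sum}) and (\ref{final}) with Lemmas 1 and 6,
$$
\p(X\ge e^\theta)\le e^{-(1-\eta)\Phi(\theta-\eta)+o(R)}+2e^{-2R}+e^{-(\gamma-o(1))d^2\ell/2}.
$$
We have $R\le d^2\ell/2$. By (\ref{Phi}), letting $\eta\to0$ and $\gamma\to1$ proves Theorem 2.
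\qed

\section{Proof of Theorem 3.}

Recall that $\sigma\to0$. Now put
$$
R=\min_{0\le y\le\theta}\Bigl(\frac{(\theta-y)^2}{2\sigma^2}+\frac{y\,n^2\ell}{\Lambda}\Bigr)
\asymp\min\Bigl(\frac{n^2p}{h^2},\frac{n^2\ell}{\Lambda}\Bigr),
$$
and note that $k/p\le\Lambda\le2hp^{-\Delta}$. For a symmetric $n\times n$ matrix $W$, let $t(F,W)$ be the average of $\prod_{uv\in E(F)}W_{\phi(u)\phi(v)}$ over all maps $\phi:V(F)\to\{1,\ldots,n\}$. The sign $\int$ denotes the average of the entries of a vector or matrix, and powers under this sign are entrywise.

\medskip\noindent{\bf The lower bound on the probability.}
If $n^2\ell/\Lambda\gg\sigma^{-2}$, then $R\sim\theta^2/(2\sigma^2)$ and Lemma 4 applies. Otherwise $h\lesssim p^{1-\Delta}$, so $p\to0$, $\Lambda=o(n)$ and $h\ell=o(R)$.

Let $y$ be optimal, and let $B$ join $s=\lceil(y+2\eta)n/\Lambda\rceil$ vertices to all the others. Then $\pi(B)\ge p^{sn}$ and $sk=o(n)$. Every term of the sum $\Lambda$ is $o(\Lambda)$. Considering only injections that send pairwise nonadjacent vertices to the $s$ centers, we get
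$$
\rho_j(B)\ge(1-o(1))\sum_{i\le j}\frac{(s\Lambda/n)^i}{i!}\ge e^{y+\eta}
$$
for a large fixed $j$. Apply Lemma 5 with $g=\theta-y$, and let $\eta\to0$.

\medskip\noindent{\bf The upper bound when $h\ge p^{-4\Delta}$.}
Here $R\sim\theta^2/(2\sigma^2)$. By Lemmas 1 and 2, it suffices to verify (\ref{key}) with $S=\emptyset$, $\G=\D$, $y=0$ and $q=\lfloor\theta/\sigma^2\rfloor$. By (\ref{rho}),
$$
\log\rho(U)\le\sum_{F\ \rm connected}\Bigl(\frac1p-1\Bigr)^{e(F)}\Bigl(\frac n{n-k}\Bigr)^{v(F)}t(F,U).
$$
Single edges give $(1+o(1))\sigma^2e(U)/h$.

Stars with $j\ge2$ edges give $O(h/n)\sum_v(\deg_Uv/d)^j$. In this expression the vertices of degree below $2d$ contribute $O(V)$. By (\ref{deg}), the others contribute $\lesssim hR/(n^2p^\Delta)=o(1)$.

A connected $F$ that is not a star has fractional matching number $\nu\ge3/2$, and $v(F)-1\le e(F)\le\Delta\nu$. Proposition 1 gives $t(F,U)\le(\int U)^\nu$. Since $\int U\lesssim p/h$, we have $t(F,U)p^{-e(F)}\le(Ch^{-3/4})^\nu$. These subgraphs therefore give
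$$
\lesssim h\sum_{v\ge3}C^v\,(Ch^{-3/4})^{\max(3/2,\,(v-1)/\Delta)}\lesssim h^{-1/8}.
$$
This proves (\ref{key}).

\medskip\noindent{\bf The upper bound when $h<p^{-4\Delta}$.}
Now $p\to0$, $k^2=o(n)$ and $R\gg n^{3/2}$. We cover the set of graphs by convex sets, as in \cite{CoD}. Let
$$
\|A\|_\Box=n^{-2}\max_{S,S'}\Bigl|\sum_{i\in S,\,j\in S'}A_{ij}\Bigr|.
$$

\begin{lemma}
Let $A$ and $W$ be symmetric matrices with entries in $[0,1]$. If $\|A-W\|_\Box\le\varepsilon$ and $h\varepsilon p^{-2\Delta}\to0$, then $t(H,A)\le(1+o(1))\,t(H,\max(W,p))$.
\end{lemma}
\proof
Put $W'=\max(W,p)$ and $A'=A+W'-W\ge A$. Consider the densities of subgraphs of $H$ in which each edge carries one of the matrices $A'$, $W'$. We prove two claims by induction on the number of edges. Deleting an edge multiplies the density by at most $2/p$. Changing an edge from $W'$ to $A'$ multiplies it by $1+O(\varepsilon p^{-2\Delta})$.

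Fix an edge, and let $t_0,t_{A'},t_{W'}$ be the densities with this edge deleted, or carrying $A'$, or carrying $W'$. Average first over its two endpoints. This bounds $|t_{A'}-t_{W'}|$ by $O(\varepsilon)$ times the density with all edges at these endpoints deleted. By induction, the latter density is at most $(2/p)^{2\Delta-2}t_0$. Since $t_{W'}\ge pt_0$, both claims follow. Now change the $h$ edges of $H$ one at a time.
\qed

Take $\varepsilon=n^{-1/4}$. Then $h\varepsilon p^{-2\Delta}\le n^{6/25-1/4}\to0$. By the weak regularity lemma \cite{FK}, the adjacency matrices can be covered by $\exp(O(n/\varepsilon^2))$ closed balls of radius $\varepsilon/2$ in the norm $\|\cdot\|_\Box$.

Let $I(w)=w\log\frac wp+(1-w)\log\frac{1-w}{1-p}$. Consider a closed convex set of symmetric matrices with entries in $[0,1]$ and zero diagonal. By Chernoff's bound and the minimax theorem, it contains $G$ with probability at most $\exp(-\min\sum_{i<j}I(W_{ij}))$, where the minimum is over the set.

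Fix $\eta>0$. We conclude that, outside an event of probability $e^{-(1-\eta-o(1))R}$, there is a symmetric matrix $U$ with entries in $[0,1-p]$ and zero diagonal such that $\sum_{i<j}I(p+U_{ij})\le(1-\eta)R$ and
\begin{equation}\label{mf}
\log X\le\log\frac{t(H,p+U)}{p^h}+o(1)\le\sum_{F\ \rm connected}\frac{t(F,U)}{p^{e(F)}}+o(1).
\end{equation}
It remains to show that the right-hand side is less than $\theta$.

Write $U=U_1+U_2$, where $U_1$ contains the entries not exceeding $\xi p$. Split the entropy sum accordingly as $R_1+R_2$. For $u\le\xi p$ we have $I(p+u)\ge(1-o(1))u^2/(2p)$. For $u>\xi p$ we have $I(p+u)\gtrsim\xi u$. For such $u$ we also have $I(p+u)\ge(1-o(1))\ell u^2$, as one sees by treating $u<\ell^{-2}$ and $u\ge\ell^{-2}$ separately. Hence
\begin{equation}\label{norms}
\int U_1^2\le(1+o(1))\frac{4pR_1}{n^2},\qquad
\int U_2^2\le(1+o(1))\frac{2R_2}{n^2\ell},\qquad
\int U_2\lesssim\frac{R}{\xi n^2}.
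\end{equation}

By the Cauchy--Schwarz inequality, the single edges in (\ref{mf}) give
$$
\frac hp\int U\le\sigma\sqrt{2R_1}+o(1).
$$

Next consider connected subgraphs of maximum degree $j\ge2$ that are not stars. By (\ref{norms}) and the assumption on $\Lambda$,
$$
\beta_j:=\int(U/p)^j\lesssim h^{-2}+(\Lambda p^j)^{-1}=o(1).
$$
The number $k_j$ of vertices of $H$ of degree at least $j$ is at most $\min(2h,\Lambda p^j)$, so $k_j\beta_j\lesssim1$. By Proposition 1, each of these subgraphs contributes at most $\beta_j^{e(F)/j}$. Together they give at most $k_j\sum_{m>j}C^m\beta_j^{m/j}=o(1)$.

Finally, let $u_1,u_2$ be the vectors of row averages of $U_1,U_2$. A star with $j\ge2$ edges contributes $\int((u_1+u_2)/p)^j$. For any fixed $\zeta>0$ this is at most
$$
(1+\zeta)\,p^{-j}\int u_2^2+O(h^{-2}).
$$
There are $O(h)$ such stars, and the sum of $p^{-j}$ over them is at most $\sum_v(1+1/p)^{\deg_Hv}\sim\Lambda$.

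Averaging the square of $U_2(i,j)-u_2(i)-u_2(j)+\int U_2$ shows that
$$
2\int u_2^2\le\int U_2^2+\Bigl(\int U_2\Bigr)^2.
$$
Moreover, $\Lambda(\int U_2)^2\lesssim p\ell/(\xi h)^2=o(1)$. By (\ref{norms}), the stars give at most $\Lambda R_2/(n^2\ell)+o(1)$.

Altogether,
$$
\log X\le\sigma\sqrt{2R_1}+\frac{\Lambda R_2}{n^2\ell}+o(1).
$$
By the definition of $R$, the first two terms sum to at most $\theta$ whenever $R_1+R_2\le R$. Since $R_1+R_2\le(1-\eta)R$, rescaling gives $\log X\le\theta\sqrt{1-\eta}+o(1)<\theta$. Letting $\eta\to0$ proves Theorem 3.
\qed

\begin{thebibliography}{99}

\bibitem{Aug} F. Augeri, Nonlinear large deviation bounds with applications to Wigner matrices and sparse Erd\H{o}s--R\'enyi graphs. {\it Ann. Probab.} 48 (2020), 2404--2448.

\bibitem{BB} A. Basak, R. Basu, Upper tail large deviations of regular subgraph counts in Erd\H{o}s--R\'enyi graphs in the full localized regime. {\it Comm. Pure Appl. Math.} 76 (2023), 3--72.

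\bibitem{BGLZ} B. B. Bhattacharya, S. Ganguly, E. Lubetzky, Y. Zhao, Upper tails and independence polynomials in random graphs. {\it Adv. Math.} 319 (2017), 313--347.

\bibitem{Cha} S. Chatterjee, The missing log in large deviations for triangle counts. {\it Random Structures Algorithms} 40 (2012), 437--451.

\bibitem{CD} S. Chatterjee, A. Dembo, Nonlinear large deviations. {\it Adv. Math.} 299 (2016), 396--450.

\bibitem{CHMS} A. Cohen Antonir, M. Harel, F. Mousset, W. Samotij, Upper tails for irregular graphs beyond the mean-field regime. arXiv:2606.14564.

\bibitem{CoD} N. Cook, A. Dembo, Large deviations of subgraph counts for sparse Erd\H{o}s--R\'enyi graphs. {\it Adv. Math.} 373 (2020), 107289.

\bibitem{DK} B. DeMarco, J. Kahn, Upper tails for triangles. {\it Random Structures Algorithms} 40 (2012), 452--459.

\bibitem{Fin} H. Finner, A generalization of H\"older's inequality and some probability inequalities. {\it Ann. Probab.} 20 (1992), 1893--1901.

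\bibitem{FK} A. Frieze, R. Kannan, Quick approximation to matrices and applications. {\it Combinatorica} 19 (1999), 175--220.

\bibitem{GS} P. Gao, C. M. Sato, A transition of limiting distributions of large matchings in random graphs. {\it J. Combin. Theory Ser. B} 116 (2016), 57--86.

\bibitem{HMS} M. Harel, F. Mousset, W. Samotij, Upper tails via high moments and entropic stability. {\it Duke Math. J.} 171 (2022), 2089--2192.

\bibitem{HMS2} M. Harel, F. Mousset, W. Samotij, Upper tails for arithmetic progressions revisited. Preprint (2024).

\bibitem{HSF} Y. Hong, J.-L. Shu, K. Fang, A sharp upper bound of the spectral radius of graphs. {\it J. Combin. Theory Ser. B} 81 (2001), 177--183.

\bibitem{Jan} S. Janson, The numbers of spanning trees, Hamilton cycles and perfect matchings in a random graph. {\it Combin. Probab. Comput.} 3 (1994), 97--126.

\bibitem{JOR} S. Janson, K. Oleszkiewicz, A. Ruci\'nski, Upper tails for subgraph counts in random graphs. {\it Israel J. Math.} 142 (2004), 61--92.

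\bibitem{Pan} D. Panchenko, Deviation inequality for monotonic Boolean functions with application to the number of $k$-cycles in a random graph. {\it Random Structures Algorithms} 24 (2004), 65--74.

\bibitem{Raz} A. Raz, Upper tail bounds for cycles. {\it SIAM J. Discrete Math.} 34 (2020), 1770--1792.

\end{thebibliography}

\end{document}
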